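# Approximate Matching and Vertex Cover in $\widetilde O(\log^{2/5} n)$ Rounds of the Low-Memory MPC Model

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the low-memory *Massively Parallel Computation (MPC)* model, a machine stores only $n^\delta$ words, for an arbitrary constant $\delta>0$. On uniformly sparse graphs, matchings can be found in $\mathrm{poly}(\log\log n)$ rounds of this model. On general graphs, the best bound has stood at $\widetilde O(\sqrt{\log n})$ since 2018, even for constant-factor approximations.

We give $\widetilde O(\log^{2/5}n)$-round algorithms for $(1+\varepsilon)$-approximate *maximum matching* and $(2+\varepsilon)$-approximate *minimum vertex cover* in general graphs. They use total memory $\widetilde O(m)+n^{1+o(1)}$.

The main ingredient is a cost reduction technique that takes the place of degree reduction. We split the edges into blocks with few large eigenvalues. A single machine can then search through all nearly independent sets of a block, although it never sees the whole block. A container theorem allows each block to choose among these sets from a small sample, so that many choices can be simulated at once.

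## 1 Introduction

The MPC model [KSV10, GSZ11] is the standard abstraction of large-scale parallel computation, and matching has long been its main test problem. With near-linear memory per machine, approximate matchings [CŁM+18] and maximal matchings [BHH19] take $\mathrm{poly}(\log\log n)$ rounds.

With strongly sublinear memory, such bounds need the graph to be sparse. Brandt, Fischer, and Uitto [BFU18] and, independently, Behnezhad, Derakhshan, Hajiaghayi, and Karp [BDHK18] reduce the maximum degree of a graph with arboricity $\lambda$ to $\mathrm{poly}(\lambda,\log n)$ in $O(\log^2\log n)$ rounds. Ghaffari, Grunau, and Jin [GGJ20] later improved this to $O(\log\log n)$ rounds. For general graphs, which are the declared goal of [BFU18], the state of the art is the $\widetilde O(\sqrt{\log n})$ bound of Ghaffari and Uitto [GU19] and Onak [Ona18]. This leaves the following question.

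> *Can the exponent $1/2$ be lowered on general graphs, at least for a constant approximation of maximum matching?*

Azarmehr, Behnezhad, Ghafari, and Sudan [ABGS25] describe any such improvement as a major open problem. They also prove that it cannot come from a better non-adaptive local computation algorithm. The barrier has recently been broken for orientations, densest subgraphs, and core numbers [GG25, MPS26]. These problems are solved by peeling with a fixed threshold, and [MPS26] leaves matching open because its threshold changes from step to step.

**Low-Memory MPC Model for Graph Problems:** The input graph has $n$ vertices and $m$ edges and is spread arbitrarily over machines with $O(n^\delta)$ words each, for a constant $0<\delta<1$. In a round, every machine computes locally and then sends and receives $O(n^\delta)$ words. As usual, local computation is limited in space but not in time. We make use of this: our machines perform exhaustive searches in space $n^{o(1)}$ and time $2^{n^{o(1)}}$. We write w.h.p. for probability at least $1-n^{-c}$, where $c$ is any desired constant.

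We answer the question affirmatively.

**Theorem 1.1.** *There is an $O(\log^{2/5}n\cdot(\log\log n)^8)$-round low-memory MPC algorithm that, in any graph, w.h.p. computes a matching $M$ and a vertex cover $Z$ with $|Z|=O(|M|)$. Its total memory is $\widetilde O(m)+n^{1+o(1)}$.*

No matching is larger than a vertex cover, so both outputs are constant approximations. The round complexity improves polynomially on [GU19, Ona18], for every $\delta$. Repeating the algorithm sharpens the ratio.

**Corollary 1.2.** *For $0<\varepsilon\le 1/2$, a $(2+\varepsilon)$-approximate maximum matching and a $(2+\varepsilon)$-approximate minimum vertex cover can be computed w.h.p. in $\widetilde O(\log^{2/5}n)\cdot\log(1/\varepsilon)$ low-memory MPC rounds.*

For constant $\varepsilon$, Mitrović and Sheu [MS25] compute a $(1+\varepsilon)$-approximate matching in MPC with $O(\varepsilon^{-7}\log(1/\varepsilon))$ calls to any constant-approximation algorithm and a constant number of further rounds. This gives the next result.

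**Corollary 1.3.** *For every constant $\varepsilon>0$, a $(1+\varepsilon)$-approximate maximum matching can be computed w.h.p. in $\widetilde O(\log^{2/5}n)$ low-memory MPC rounds.*

We do not reach $\mathrm{poly}(\log\log n)$ rounds, and we do not improve the bounds for exactly maximal matchings or for maximal independent sets.

### Related Work

The closest algorithmic idea is due to Davies-Peck [Dav26]. He clusters the edges and lets each vertex divide its capacity among the clusters, which yields $O(\log n/\log^2\log n)$ rounds in the LOCAL model. His clusters have small diameter and are solved centrally, whereas ours can be far too large for one machine.

We also build on ideas from other areas.

- The connection between many large eigenvalues and small dense sets is due to Arora, Barak, and Steurer [ABS10]. Lemma 3.2 is a version of it that runs in few rounds.
- Searching the top eigenspace is the subspace enumeration of [Kol11, ABS10]. We find that space by randomized subspace iteration [HMT11].
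- Graph containers go back to Kleitman and Winston [KW82]. Carlson, Davies, Kolla, and Potukuchi [CDKP23] combined them with subspace enumeration for approximate counting.
- We use multiplicative weights [AHK12], vertex hashing [AKLY16], filtering [LMSV11], and graph exponentiation [LW10].

## 2 Algorithm Outline and Roadmap

The usual algorithm removes high-degree vertices while halving a degree threshold $\log n$ times. To simulate $t$ halvings at once, it gathers balls of radius $t$ in a sampled graph of degree $2^t$. These balls have size $2^{t^2}$, which forces $t=O(\sqrt{\log n})$. We measure progress differently, and we supplement the local views with global information.

Throughout, $n$ is large, logarithms are binary, $k=\log n$, and $\Lambda=\log k$.

We use the following standard rounding of a fractional matching $x$ of total value $|x|\ge1$. Select each edge $e$ with probability $x(e)/4$ and keep the isolated selected edges. The size of the result has mean at least $|x|/8$ and second moment at most $|x|^2$. By the Paley–Zygmund inequality, the best of $O(k)$ parallel trials has size $\Omega(|x|)$ w.h.p. If $|x|<1$, a single edge suffices.

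It is enough to handle bipartite graphs with an additive error.

**Lemma 2.1.** *In a bipartite graph with $\bar n\le n$ vertices and at most $m$ edges, one can w.h.p. compute a matching $M$ and a vertex cover $Z$ with $|Z|=O(|M|+\bar n/k)$. This takes $O(k^{2/5}\Lambda^8)$ rounds and total memory $O(m)+n^{1+o(1)}$.*

*Proof of Theorem 1.1.* For each power of two $b\le n/2$, choose $J=\Theta(k)$ independent random maps $h_1,\dots,h_J$ from the vertices to $[b]$. For each $i$, form a bipartite graph on two copies of $[b]$, where an edge $uv$ with $u<v$ joins the left copy of $h_i(u)$ to the right copy of $h_i(v)$. Apply Lemma 2.1 to all these graphs in parallel.

Each matching lifts to a subgraph of the input with maximum degree two. Giving its edges value $1/2$ and rounding, we get a matching of proportional size. Let $M$ be the largest of these. Each cover gives a set $C_{b,i}\subseteq[b]$ such that $h_i$ maps an endpoint of every edge into $C_{b,i}$. If some $|C_{b,i}|$ exceeds $b/64$, then $|M|=\Omega(b)$.

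Let $b$ be smallest such that $|C_{b,i}|\le b/64$ for all $i$. If there is no such $b$, then $|M|=\Omega(n)$ and we output all vertices. Otherwise, let $Z$ contain the vertices $v$ with $h_i(v)\in C_{b,i}$ for at least $J/2$ indices. This is a vertex cover.

For fixed sets $C_{b,i}$ of size at most $b/64$, each vertex qualifies independently with probability at most $2^J64^{-J/2}=4^{-J}$. So the probability that $b$ vertices qualify for some choice of the sets is at most $2^{bJ}n^b4^{-bJ}=(n2^{-J})^b$. Hence $|Z|<b$ w.h.p. Either $b=1$ and $Z$ is empty, or $|M|=\Omega(b)$ by minimality of $b$. ∎

*Proof of Corollary 1.2.* Run the algorithm repeatedly on the unmatched vertices, and let $M$ be the union of the matchings. Each run lowers the maximum matching size of the remaining graph by a constant factor. After $O(\log(1/\varepsilon))$ runs, the last cover $Z$ has size at most $\varepsilon|M|$. Then $Z\cup V(M)$ is a vertex cover of size at most $(2+\varepsilon)|M|$. ∎

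To prove Lemma 2.1, we maintain a partition of the remaining edges and reduce its cost. Set $\gamma=k^{-2/5}$.

**Definition 2.2 (Blocks).** A *block* is a nonempty set $B$ of edges. Let $S_B$ and $T_B$ be its sets of left and right endpoints, and let $V_B=S_B\cup T_B$. Its *cost* is
$$\phi(B)=(|S_B||T_B|)^{(1+\gamma)/2}\,|B|^\gamma .$$
The probability measure $\mu_B$ on $V_B$ spreads mass $1/2$ uniformly over each side.

Removing edges never increases the cost. Moreover, for any $W\subseteq V_B$:

- **(C1)** The edges of $B$ inside $W$ cost at most $\mu_B(W)^{1+\gamma}\phi(B)$.
- **(C2)** The edges of $B$ touching $W$ split into two blocks of total cost at most $2\sqrt{\mu_B(W)}\,\phi(B)$.
- **(C3)** Any $\theta$-fraction of the edges of $B$ costs at most $\theta^\gamma\phi(B)$.

Indeed, if $W$ contains fractions $a$ and $b$ of the two sides, then $ab\le\mu_B(W)^2$ and $\sqrt a+\sqrt b\le2\sqrt{\mu_B(W)}$.

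We use the following parameters, where the entries of the second row are rounded up to integers.

| $R$ | $\log K$ | $\log D$ | $\log K_1$ | $\log N$ | $\log N_1$ | $h$ |
|---|---|---|---|---|---|---|
| $k^{1/5}/\Lambda$ | $k^{2/5}/\Lambda$ | $k^{3/5}/\Lambda^3$ | $k^{3/5}/\Lambda^2$ | $k^{4/5}$ | $k/\Lambda$ | $k^{2/5}/\Lambda$ |

Write $a\ll b$ for $\log a=o(\log b)$. Then
$$k\ll D^\gamma\ll2^R\ll K\ll D\ll K_1\ll n^\gamma\ll N\ll N_1\ll n,$$
and the following relations hold.

- **(P1)** $K\ll N^\gamma$ and $K_1\ll N_1^\gamma$.
- **(P2)** $2^{R\log_K n}=N^{O(1)}$ and $D^{\log_{K_1}n}=N_1^{O(1)}$.
- **(P3)** $N^R=N_1^{O(1)}$ and $n^{\gamma h}=N_1^{O(1)}$.
- **(P4)** $(\log_KD)^2+(\log D)/R=o(h)$.

Each phase of the algorithm achieves the following.

**Lemma 2.3.** *Suppose that at most $nN_1$ edges are partitioned into blocks of total cost $\Phi\le\bar n\,n^{3\gamma}$. In $O(\Lambda^4)$ rounds and with total memory $n^{1+o(1)}$, one can w.h.p. compute*

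- *a matching $M$ and a vertex set $Z$ with $|Z|=O(|M|+\bar n/k^2)$, and*
- *a partition of the edges not touching $Z$ into blocks of total cost at most $D^{-\gamma/2}\Phi$.*

*Proof of Lemma 2.1.* First suppose that there are at most $nN_1$ edges. Start with a single block, whose cost is at most $\bar n\,n^{3\gamma}$. Apply Lemma 2.3 repeatedly, each time moving $Z\cup V(M)$ into the cover and deleting the incident edges. After $O(k/\log D)=O(k^{2/5}\Lambda^3)$ phases, the total cost is at most $\bar n/k^2$. Then add the smaller side of every block to the cover. The smaller side of $B$ has at most $\phi(B)$ vertices.

If there are more edges, run this procedure on $nN_1$ random edges and delete the resulting cover. By a union bound over the $2^n$ vertex sets, w.h.p. at most a $2/N_1$ fraction of the edges survives. So $O(\Lambda)$ repetitions suffice.

The matchings of all phases are vertex-disjoint, and the additive errors sum to $O(\bar n/k)$. ∎

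It remains to prove Lemma 2.3. By (C1)–(C3), a block makes progress if, after some vertices are deleted, almost all of its edges lie in small sets with little overlap. The block has many options for which vertices to delete. The blocks must coordinate their choices, since a vertex belongs to many of them. Section 3 solves this coordination problem centrally, and Section 4 implements the solution in MPC.

## 3 A Centralized Cost Reduction Algorithm

Section 3.1 describes one phase, and Section 3.2 proves that it has the guarantees of Lemma 2.3. Section 3.3 proves the two structural lemmas on which the phase rests.

### 3.1 Algorithm Description

**Definition 3.1 (Weighted Graph).** A *weighted graph* has a set $V$ of at most $n$ vertices, a probability measure $\mu\ge1/(2n)$ on $V$, and nonnegative edge weights $w$. The edges at each vertex $v$ weigh at most $\mu(v)$ in total. Its *operator* is the matrix $P(v,u)=w(uv)/\mu(v)$, where parallel edges are added up. For a vertex set $A$, we write $w(A)$ for the weight of the edges inside $A$.

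Inner products and norms are taken in $L^2(\mu)$. The operator $P$ is self-adjoint, its rows sum to at most one, and $\langle1_A,P1_A\rangle=2w(A)$.

**Lemma 3.2.** *Let $(g,L)$ be $(K,N)$ or $(K_1,N_1)$, and let $\ell=\lceil\log_gn\rceil$. Every weighted graph has a family of at most $g^4L$ vertex sets, each of measure at most $1/L$, with the following property. Take any subgraph formed by edges that lie inside none of the sets. For every $0<\eta\le1$, its operator has at most $L^3\eta^{-2\ell}$ eigenvalues of absolute value at least $\eta$.*

A phase consists of four steps.

**Sampling Step:** For each block whose sides differ in size by a factor above $n^{8\gamma}$, put the smaller side into a set $Z_0$ and discard the block. This adds at most $\Phi n^{-4\gamma}$ vertices. The other blocks satisfy $\sum_B|V_B|\le2n^{4\gamma}\Phi\le 2\bar n\,n^{7\gamma}$. Add to $Z_0$ every vertex that lies in more than $n^{8\gamma}$ of them. Then $|Z_0|\le3\bar n\,n^{-\gamma}\le\bar n/k^2$. We keep $V_B$ and $\mu_B$ unchanged for the rest of the phase.

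Call $v$ *heavy* in $B$ if its degree in $B$ exceeds $2^R\mu_B(v)|B|$. The heavy vertices have measure at most $2^{1-R}$.

Draw $m_B=|V_B|\lceil n^{2\gamma}\rceil$ edges of $B$ independently and uniformly. Let $H_B$ be the multigraph on $V_B$ of those samples that touch neither $Z_0$ nor a heavy vertex, each with weight $1/(2^{R+1}m_B)$. By a Chernoff bound, w.h.p. every $v$ has degree at most $2^{R+1}m_B\mu_B(v)$ in $H_B$. So $H_B$ is a weighted graph, and its maximum degree is $n^{O(\gamma)}$.

**Partition Step:** Apply Lemma 3.2 to $H_B$ with $(K_1,N_1)$, and remove from $H_B$ all edges inside the resulting sets. From now on, $H_B$ denotes what is left.

**Pricing Step:** The options of a block are collected in a list.

**Definition 3.3 (Catalogue).** An *entry* for $B$ is a set $X\subseteq V_B$ together with a family $\mathcal W$ of vertex sets such that

1. every $W\in\mathcal W$ has measure at most $N^{-1/2}$,
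2. these measures sum to at most $K^9$, and
3. the edges of $H_B$ inside $X$ but inside no $W\in\mathcal W$ weigh at most $2/D$.

A *catalogue* is a list of $2^{N^{O(1)}}$ entries such that, for every $A\subseteq V_B$ with $w(A)\le D^{-8}$, some entry has $\mu_B(A\setminus X)\le4^{-R}$.

Catalogues exist by Lemma 3.6 below. Fix one for every block. Let $\omega_B$ be $\bar n\phi(B)/(k^2\Phi)$ rounded down to a power of two, so that $\sum_B\omega_B\le\bar n/k^2$.

In each iteration $i=0,\dots,R-1$, every block chooses an entry, with set $X_B^i$. For $v\in V_B\setminus Z_0$, let $t_B^i(v)$ be the number of iterations $i'<i$ with $v\notin X_B^{i'}$. Define the *prices* $y_B^i$ by
$$\sigma^i(v)=1+\sum_{B:\,v\in V_B}\omega_B\,\mu_B(v)\,2^{t_B^i(v)},\qquad y_B^i(v)=\frac{2^{t_B^i(v)}}{\sigma^i(v)} .$$
Vertices of $Z_0$ have price zero. Thus $0\le y_B^i\le2^R$, and
$$\sum_B\omega_B\,\mu_B(v)\,y_B^i(v)\le1\quad\text{for every }v. \tag{1}$$

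The *loss* of an entry is $\langle y_B^i,1_{V_B\setminus X}\rangle$, the price of the vertices that it leaves out. The block draws a fresh sample of $N^{O(1)}$ vertices from $\mu_B$ and chooses the first entry with the smallest empirical loss. By Hoeffding's inequality and a union bound over the catalogue, w.h.p. the loss of this entry is within $2\cdot2^{-R}$ of the minimum.

**Selection Step:** For every $B$ and $i$, compute nonnegative values $x_B^i$ on the edges of $H_B$ that satisfy the following, where $x(v)$ denotes the total value at $v$:
$$x_B^i(v)\le\mu_B(v)\,y_B^i(v)\ \text{ for all }v,\qquad \text{minimum loss}=O\big(|x_B^i|+2^{-R}\big). \tag{2}$$
Lemma 4.5 shows how to find such values. By (1), each $\sum_B\omega_Bx_B^i$ is a fractional matching. Round the largest of these $R$ fractional matchings to obtain $M$. Set
$$Z=Z_0\cup\{v\notin Z_0:\sigma^R(v)>2^{R/4}\}.$$

Let $Y_B$ consist of the heavy vertices of $B$ and the vertices $v\in V_B\setminus Z$ with $t_B^R(v)\ge R/2$. Let $\mathcal W_B$ consist of the sets from the partition step and the sets of the $R$ chosen entries. Each edge of $B$ that does not touch $Z$ follows the first rule that applies.

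1. If it touches $Y_B$, it joins one of the two blocks from (C2).
2. If it lies inside a set of $\mathcal W_B$, it joins a new block for the first such set.
3. Otherwise, it joins the *remainder block* of $B$.

### 3.2 Proof of Correctness

**Lemma 3.4.** *W.h.p., $|Z|=O(|M|+\bar n/k^2)$.*

*Proof.* Sums over $v$ below exclude $Z_0$. Initially, $\sum_v\ln\sigma^0(v)\le\sum_B\omega_B\le\bar n/k^2$. In iteration $i$,
$$\ln\sigma^{i+1}(v)-\ln\sigma^i(v)\le\sum_{B:\,v\in V_B\setminus X_B^i}\omega_B\,\mu_B(v)\,y_B^i(v).$$
Summed over $v$, the right-hand side is the $\omega$-weighted sum of the chosen losses. By (2), it is $O(\sum_B\omega_B|x_B^i|+\bar n/k^2)=O(|M|+\bar n/k^2)$.

Hence $\sum_v\ln\sigma^R(v)=O(R(|M|+\bar n/k^2))$. Every term is nonnegative, and each vertex of $Z\setminus Z_0$ contributes $\Omega(R)$. ∎

**Lemma 3.5.** *W.h.p., the new blocks have total cost at most $D^{-\gamma/2}\Phi$.*

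*Proof.* We treat the three rules in turn.

*Rule 1.* We have $\sum_{v\notin Z}\sigma^R(v)\le\bar n2^{R/4}$. Each non-heavy $v\in Y_B$ contributes at least $\omega_B\mu_B(v)2^{R/2}$ to this sum through $B$. Therefore
$$\sum_B\phi(B)\,\mu_B(Y_B)\le\big(2^{1-R}+2k^22^{-R/4}\big)\Phi .$$
By (C2) and the Cauchy–Schwarz inequality, these blocks cost $O(k2^{-R/8})\Phi\le D^{-\gamma}\Phi$.

*Rule 2.* By (C1) and (P1), the blocks coming from $B$ cost at most
$$\big(K_1^4N_1^{-\gamma}+RK^9N^{-\gamma/2}\big)\phi(B)\le D^{-\gamma}\phi(B).$$

*Rule 3.* Consider a sampled edge in the remainder block. It belongs to $H_B$. Each of its endpoints is left out in fewer than $R/2$ iterations, so the edge lies inside some $X_B^i$. By Definition 3.3, such edges weigh at most $2R/D$ in total. They therefore form at most a $2^{R+2}R/D$ fraction of the $m_B$ samples.

We now pass from the sample to all of $B$. The remainder block is determined by the set $(Z\cup Y_B)\cap V_B$ and the nonempty sets of $\mathcal W_B$. Moreover,
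$$\sum_{W\in\mathcal W_B}|W|\le2|V_B|(K_1^4+RK^9)\le n^\gamma|V_B|.$$
So there are only $2^{O(kn^\gamma|V_B|)}$ candidates for the remainder block. For a fixed candidate, the sampled fraction falls below the true fraction by more than $1/D$ with probability at most $\exp(-2m_B/D^2)$. Since $m_B\ge n^{2\gamma}|V_B|$, a union bound applies.

Thus the remainder block contains at most a $D^{-2/3}$ fraction of $B$. By (C3), it costs at most $D^{-2\gamma/3}\phi(B)$.

The three bounds add up to at most $D^{-\gamma/2}\Phi$. ∎

### 3.3 Small Sets and Containers

The proof of Lemma 3.2 follows a random walk. Before each step, it covers the edges that would keep the walk from spreading.

*Proof of Lemma 3.2.* For every vertex $u$, we define nonnegative functions $f_j^u$ on $V$, starting with $f_0^u=1_{\{u\}}/\mu(u)$. In step $j$, we put $\bar f^v=\sum_uP(v,u)f_j^u$ and create some vertex sets. We let $P_j$ be the operator of the edges inside none of these sets, and we put $f_{j+1}^v=\sum_uP_j(v,u)f_j^u$. By induction,
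$$\sum_s\mu(s)f_j^u(s)\le1,\qquad\sum_u\mu(u)f_j^u(s)\le1, \tag{3}$$
and the same holds for $\bar f$. In particular, all values are at most $2n$.

We maintain the invariant $\|f_j^u\|^2\le\beta_j:=2n/g^j$, and we stop at the first $j$ with $\beta_j\le L^3$. This $j$ is at most $\ell$.

Consider a step with $\beta=\beta_j>L^3$. By convexity, $\|\bar f^v\|^2\le\beta$. Call $(u,v)$ *close* if $\langle f_j^u,\bar f^v\rangle>\beta/g$. If every close pair lies inside a created set, then the invariant is preserved, because
$$\|f_{j+1}^v\|^2\le\langle f_{j+1}^v,\bar f^v\rangle=\sum_uP_j(v,u)\langle f_j^u,\bar f^v\rangle\le\beta/g .$$

*Creating the sets.* Let $\rho=1/(33L)$. There are at most $k$ numbers $p=2^i\beta/(4g)\le2n$ with integer $i\ge0$. For each of them, create $g^3L$ independent sets as follows. Every vertex $s$ picks $z_s$, which is a uniform sign with probability $q_s=\min\{1,\rho p^2\mu(s)/\beta\}$ and zero otherwise. Put $\xi(f)=\sum_sz_sf(s)/p$, and create
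$$W=\{u:\ |\xi(f_j^u)|\ge1/2\ \text{ or }\ |\xi(\bar f^u)|\ge1/2\}.$$
Note that $\mathbb E\,\xi(f)^2\le\rho$ whenever $\|f\|^2\le\beta$. Over all steps, there are at most $k^2g^3L\le g^4L$ sets.

*Close pairs are covered.* Let $(u,v)$ be close, and let $\nu(s)=\min\{f_j^u(s),\bar f^v(s)\}$. By (3), the $s$ with $\nu(s)<\beta/(4g)$ contribute at most $\beta/(2g)$ to the inner product. By Cauchy–Schwarz, the other $s$ satisfy $\sum_s\mu(s)\nu(s)^2\ge\beta/(8g^2)$. So for one of our values $p$, the set $I=\{s:\nu(s)\ge p\}$ satisfies
$$\beta/(32kg^2)\le p^2\mu(I)\le\beta .$$
It follows that $\rho/(32kg^2)\le\sum_{s\in I}q_s\le\rho$.

With probability at least $(1-\rho)\sum_{s\in I}q_s$, exactly one $z_s$ with $s\in I$ is nonzero. It contributes at least $1$ in absolute value to both $\xi(f_j^u)$ and $\xi(\bar f^v)$. Independently, with probability at least $1-8\rho$, the vertices outside $I$ contribute less than $1/2$ in absolute value to both. Hence $u,v\in W$ with probability $\Omega(1/(kg^2L))$. As $g\gg k$, w.h.p. every close pair is covered.

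*The sets are small.* Let $\psi(x)=\min\{1,\max\{0,4|x|-1\}\}$. This function is $4$-Lipschitz and at most $16x^2$, and it equals $1$ for $|x|\ge1/2$. Put
$$\Psi=\sum_u\mu(u)\big(\psi(\xi(f_j^u))+\psi(\xi(\bar f^u))\big).$$
Then $\mu(W)\le\Psi$ and $\mathbb E\Psi\le32\rho$. By (3), changing one $z_s$ changes $\Psi$ by at most $16/p$. The Efron–Stein inequality gives $\operatorname{Var}\Psi\le\sum_sq_s(16/p)^2\le256\rho/\beta$. By Chebyshev's inequality,
$$\Pr[\mu(W)>1/L]\le256/(\rho\beta)=O(L^{-2}).$$
So with probability $1-o(1)$, all sets have measure at most $1/L$.

*Eigenvalues.* Let $Q$ be the operator of a subgraph of the uncovered edges, and let $j$ be the final index. Entrywise, $Q$ is at most every $P_i$, so $Q^j(u,s)\le\mu(s)f_j^u(s)$. Therefore
$$\operatorname{tr}Q^{2j}=\sum_{u,s}\frac{\mu(u)}{\mu(s)}Q^j(u,s)^2\le\sum_u\mu(u)\|f_j^u\|^2\le L^3 .$$
Each eigenvalue of absolute value at least $\eta$ contributes at least $\eta^{2\ell}$ to this trace. ∎

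The next lemma provides catalogues, with room to spare. Set $\alpha=8^{-R}$.

**Lemma 3.6.** *Every weighted graph has a family $\mathcal X$ of $2^{N^{O(1)}}$ vertex sets such that:*

1. *For every $A$ with $w(A)\le D^{-3}$, some $X\in\mathcal X$ has $\mu(A\setminus X)\le\alpha^3$.*
2. *For every $X\in\mathcal X$, there are at most $K^5N$ sets of measure at most $1/N$ such that the edges inside $X$ but inside none of these sets weigh at most $D^{-2}$.*

*Proof.* Given $A$, we construct $X$ so that it is determined by a short transcript. Let $a=\alpha^4$. We start with $X=V$ and let $F$ be the set of all edges. Deleting a vertex from $X$ also deletes its edges from $F$.

There is one epoch for each $\theta=1,\frac12,\frac14,\dots$ with $\theta>D^{-2}$, so there are at most $k$ epochs. An epoch starts with $w(F)\le\theta$ and proceeds as follows.

(i) Delete every $v$ whose edges in $F$ weigh more than $\mu(v)\theta/a$. These vertices have measure at most $2a$. Now $F$, with its weights multiplied by $a/\theta$, is a weighted graph. Let $Q$ always denote the operator of the current $F$ under this scaling.

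(ii) Take the first family given by Lemma 3.2 with $(K,N)$, and remove the edges inside its sets from $F$. By (P2), for the rest of the epoch $Q$ has only $N^{O(1)}$ eigenvalues of absolute value at least $a^6$.

(iii) While $\langle Q1_A,1\rangle>a^2$, do the following. Fix, depending only on $Q$, an $a^6$-net of the unit ball in the span of the corresponding eigenvectors. It has $2^{N^{O(1)}}$ points, and some point $f$ satisfies $\|f-Q1_A\|\le a^5$. Record $f$, and delete $U=\{v\in X:f(v)\ge a^2/2\}$.

(iv) Delete every $v$ with $(Q1)(v)\ge a$.

After (iv), we have $2(a/\theta)w(F)=\langle1,Q1\rangle\le a$, so the next epoch starts correctly. The part of $A$ deleted in (iv) has measure at most $\langle1_A,Q1\rangle/a\le a$.

Consider one pass through (iii). Since $Q1_A\le1$, the vertices with $Q1_A\ge3a^2/4$ have measure at least $a^2/4$, and they all lie in $X$. The vertices with $|f-Q1_A|\ge a^2/4$ have measure at most $16a^6$. So $\mu(U)\ge a^2/5$, and there are at most $5/a^2$ passes over all epochs. Furthermore, $\langle1_A,Q1_A\rangle\le2w(A)/\theta\le2/D\le a^5$, which gives
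$$\mu(A\cap U)\le2a^{-2}\big(\langle1_A,Q1_A\rangle+a^5\big)\le4a^3 .$$

Altogether, $\mu(A\setminus X)\le3ak+20a\le\alpha^3$. The families from (ii) contain at most $kK^4N\le K^5N$ sets, and the final $F$ weighs at most $D^{-2}$. Finally, $X$ is determined by the recorded net points and their epochs, which take $N^{O(1)}$ bits. Let $\mathcal X$ consist of all possible outcomes. ∎

## 4 Implementation of the Cost Reduction Algorithm in MPC

Sorting, aggregation, and concurrent reading of records of size $n^{o(1)}$ take $O(1)$ rounds [GSZ11]. We also use graph exponentiation. If every node of a directed graph reaches $n^{o(1)}$ nodes within $r$ hops, then all nodes can collect the records of these nodes in $O(\log r)$ rounds, by repeatedly doubling the radius.

By (P3), the radius-$h$ ball around a vertex of $H_B$ has size $N_1^{O(1)}$. These balls are collected in $O(\Lambda)$ rounds. After that, $h$ steps of a LOCAL algorithm on $H_B$ with states of size $N_1^{O(1)}$ take $O(1)$ rounds.

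Section 4.1 gives each vertex a short vector of features. Section 4.2 uses the features to describe catalogue entries by short programs. Section 4.3 simulates the pricing and selection steps. All blocks are processed in parallel, and we omit the subscript $B$ where possible.

### 4.1 Partition Step and Features

The sampling step needs only the primitives above. The proof of Lemma 3.2 is a LOCAL algorithm, as follows. Each vertex draws its coordinates of all vectors $z$ in advance. Vertex $u$ never stores $f_j^u$, but only the $N_1^{O(1)}$ numbers $\xi(f_j^u)$. By linearity, one step of the construction takes two hops.

The $O(\log_{K_1}n)$ steps thus take $O(\Lambda^3)$ rounds. We run $O(k)$ copies and keep one in which all sets are small. Here and below, all numbers are rationals with $\mathrm{poly}(k)$ bits.

Let $P$ be the operator of $H_B$ after the partition step, and let $\eta=D^{-12}$. By Lemma 3.2 and (P2), $P$ has at most $r=N_1^{O(1)}$ eigenvalues of absolute value at least $\eta^2$.

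Choose $q=\Theta(r+k)$ independent uniform vectors $\zeta_i\in\{\pm1\}^{V_B}$, and let $\ell=\lceil3k/\log(1/\eta)\rceil$. The *features* of $v$ are the $q$ numbers $(P^\ell\zeta_i)(v)$. Computing them takes $O(\ell/h)=O(\Lambda^4)$ rounds. An *estimate* is a linear combination of the functions $P^\ell\zeta_i$ with $O(k)$-bit coefficients.

**Lemma 4.1.** *W.h.p., for every $A\subseteq V_B$ there is an estimate $d_A$ with $\|d_A-P1_A\|\le D^{-11}\sqrt{\mu(A)}$.*

*Proof.* Let $\mathcal U$ be the span of the eigenvectors whose eigenvalues have absolute value at least $\eta^2$. Let the columns of $O$ be a Euclidean orthonormal basis of $\{\mu\cdot u:u\in\mathcal U\}$, and let $\Omega$ have the columns $\zeta_i$.

The $q$ columns of $O^{\mathsf T}\Omega$ are independent, isotropic, subgaussian vectors of dimension at most $r$. By [Ver18, Theorem 4.6.1], w.h.p. this matrix has full row rank and smallest singular value at least $\sqrt q-O(\sqrt r+\sqrt k)\ge1$.

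So for every $u\in\mathcal U$ there is a vector $c$ with $O^{\mathsf T}\Omega c=O^{\mathsf T}u$ and Euclidean length $|c|\le|u|\le\sqrt{2n}\,\|u\|$. Then $\Omega c-u$ is orthogonal to $\mathcal U$ in $L^2(\mu)$, and
$$\|\Omega c-u\|\le\|\Omega c\|\le\sqrt{nq}\,|c|\le n^2\|u\|.$$

Let $f$ be the projection of $P1_A$ onto the eigenvalues of absolute value at least $\eta$. Then $\|P1_A-f\|\le\eta\|1_A\|$. Choose $u\in\mathcal U$ with $P^\ell u=f$ and $\|u\|\le\eta^{-\ell}\|1_A\|$. The corresponding $c$ satisfies
$$\|P^\ell\Omega c-f\|\le\eta^{2\ell}n^2\eta^{-\ell}\|1_A\|\le\eta\|1_A\|.$$

The entries of $c$ are polynomially bounded, and all features lie in $[-1,1]$. Rounding $c$ to multiples of $n^{-3}$ adds an error of at most $\eta\|1_A\|$. The total error is at most $3\eta\sqrt{\mu(A)}$. ∎

Call a set *simple* if, on each side of the block, it is obtained by comparing an estimate with an $O(k)$-bit threshold. A simple set has a description of $N_1^{O(1)}$ bits, from which a vertex can decide its own membership.

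**Lemma 4.2.** *If $w(A)\le D^{-8}$, then some simple set $\hat A$ has $w(\hat A)\le2D^{-4}$ and $\mu(A\setminus\hat A)\le6D^{-2}$.*

*Proof.* Let $S'=\{v\in S:d_A(v)\le D^{-6}\}$ and $T'=\{v\in T:d_{S'}(v)\le D^{-4}\}$, and put $\hat A=S'\cup T'$.

By Markov's inequality, $\mu(A\cap S\setminus S')\le D^6(2w(A)+D^{-11})\le3D^{-2}$. Next, $\langle1_A,P1_{S'}\rangle=\langle1_{S'},P1_A\rangle\le D^{-6}+D^{-11}$. Markov's inequality then gives $\mu(A\cap T\setminus T')\le3D^{-2}$. Finally, $w(\hat A)=\langle1_{T'},P1_{S'}\rangle\le D^{-4}+D^{-11}$. ∎

### 4.2 Construction of the Catalogues

The sets in Lemma 3.6 need not be simple. However, their edges are almost all covered by somewhat larger simple sets. We shrink these by peeling, in the manner of an $H$-partition, until they cover edges efficiently.

**Algorithm Details:** A *program* consists of

- at most $1/\alpha$ simple sets, whose union we call $X_0$,
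- at most $K^5N$ simple sets $U_1^0,U_2^0,\dots$, and
- one bit for every index $i$ and every execution of (a) below.

It has length $N_1^{O(1)}$. To run it, start with $X=X_0$ and $\mathcal W=\emptyset$. Let $F$ always denote the edges inside $X$ that are inside no set of $\mathcal W$.

There is one stage for each $\theta=1,K^{-1},K^{-2},\dots$ with $\theta>1/D$. A stage sets $\kappa=\theta/K^7$ and resets every $U_i$ to $U_i^0$. It then repeats the following two steps $\lceil\log_K(4D^9)\rceil$ times.

(a) For every $i$ whose bit is one, add a copy of the current $U_i$ to $\mathcal W$.

(b) For every $i$, simultaneously remove from $U_i$ all $v$ whose $F$-edges inside $U_i$ weigh less than $\kappa\mu(v)$.

The stage ends with a third step.

(c) For $\theta'=\theta,\,2\alpha\theta,\,(2\alpha)^2\theta,\dots$, as long as $\theta'>\theta/K$, remove from $X$ all $v$ whose $F$-edges weigh more than $\mu(v)\theta'/\alpha$.

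The output is $(X,\mathcal W)$, where $|\mathcal W|\le N^2$. By (P4), the program runs in $o(h)$ hops. So its output at a vertex and at that vertex's edges is determined by the radius-$h$ ball and the features in it.

**Lemma 4.3.** *Let $X^*$ belong to the family $\mathcal X$ of Lemma 3.6 for $H_B$. Let $X_0$ be a union of at most $1/\alpha$ simple sets with $\mu(X_0\setminus X^*)\le\alpha^2$. Then some program outputs an entry with $\mu(X_0\setminus X)\le2k\alpha$ that meets each of the three bounds of Definition 3.3 with a factor of two to spare.*

*Proof.* Let $W_1,W_2,\dots$ be the sets that Lemma 3.6 gives for $X^*$. Take $U_i^0=\{v:d_{W_i}(v)\ge D^{-3}\}$. By Lemma 4.1,
$$\mu(U_i^0)\le D^6\|d_{W_i}\|^2\le4D^6/N\le N^{-1/2}/2,$$
which is the first bound. The edges inside $W_i$ but not inside $U_i^0$ weigh at most
$$\langle1_{W_i\setminus U_i^0},P1_{W_i}\rangle\le(D^{-3}+D^{-11})\mu(W_i)\le2D^{-3}/N .$$

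Choose the bits in (a) greedily. Go through the indices in order, and add $U_i$ if the edges of the current $F$ inside it weigh more than $\kappa\mu(U_i)/(2K)$. We show by induction that every stage starts with $w(F)\le\theta$.

*Total measure.* Each added set removes weight more than $\kappa\mu(U_i)/(2K)$ from $F$. So a stage adds sets of total measure at most $2K\theta/\kappa=2K^8$. Over all stages this is at most $K^9/2$, which is the second bound.

*Edges inside $X^*$.* After (a), the $F$-edges inside any $U_i$ weigh at most $\kappa\mu(U_i)/(2K)$. Hence (b) shrinks the measure of $U_i$ by a factor of at least $K$. After the last repetition, $\mu(U_i)\le D^{-3}/N$.

An edge of $F$ inside $W_i\cap U_i^0$ now either lies inside $U_i$ or can be charged to an endpoint that left $U_i$ first. A vertex $v$ is charged less than $\kappa\mu(v)$. These edges therefore weigh at most $(D^{-3}+\kappa)/N$. Summing over $i$, the edges of $F$ inside $X^*$ weigh at most
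$$D^{-2}+K^5(3D^{-3}+\kappa)\le\alpha\theta/K .$$

*The other edges.* Suppose that $w(F)\le\theta'$ before a pass of (c). The pass removes vertices of measure at most $2\alpha$. Afterwards, the edges of $F$ touching $X_0\setminus X^*$ weigh at most $\alpha^2\cdot\theta'/\alpha=\alpha\theta'$. Those inside $X^*$ weigh at most $\alpha\theta/K\le\alpha\theta'$. So $w(F)\le2\alpha\theta'$ after the pass, and the stage ends with $w(F)\le\theta/K$.

At the end, $w(F)\le1/D$, which is the third bound. There are fewer than $k$ passes of (c) in total, so $\mu(X_0\setminus X)\le2k\alpha$. ∎

A *survey* of a block is a list of $N_1^{O(1)}$ independent samples from $\mu$, each with its radius-$h$ ball and the features in that ball. It fits on one machine.

**Lemma 4.4.** *W.h.p., the survey determines a catalogue whose entries are the outputs of programs. Given the survey, these programs can be enumerated deterministically in space $N_1^{O(1)}$.*

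*Proof.* Consider the quantities $\mu(W)$ for $W\in\mathcal W$, $w(F)$, $w(A)$, and $\mu(A\setminus X)$, over all programs and all simple sets $A$. Each is the mean under $\mu$ of a $[0,1]$-valued function of the ball. There are $2^{N_1^{O(1)}}$ such functions. By Hoeffding's inequality, a large enough survey w.h.p. approximates all their means within $1/N_1$.

*Accept* a program if, according to the survey, it meets each bound of Definition 3.3 with the bound multiplied by $3/4$. Every accepted program outputs an entry, and every program from Lemma 4.3 is accepted.

Now define a set cover instance. Its elements are the descriptions of simple sets $A$ whose surveyed weight is at most $3D^{-4}$. An accepted program covers $A$ if the surveyed value of $\mu(A\setminus X)$ is at most $4^{-R}/2$.

This instance has a solution of size at most $|\mathcal X|$. Every element has true weight at most $D^{-3}$, so we can assign it to some $X^*\in\mathcal X$ with $\mu(A\setminus X^*)\le\alpha^3$. For each $X^*$, build $X_0$ by repeatedly adding an assigned set that has measure more than $\alpha$ outside the current union. This uses at most $1/\alpha$ sets, so $\mu(X_0\setminus X^*)\le\alpha^2$. The program from Lemma 4.3 then has $\mu(A\setminus X)\le(2k+1)\alpha\le4^{-R}/4$ for every assigned $A$, so it covers all of them.

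The instance has size $s=2^{N_1^{O(1)}}$, and each of its bits is computable from the survey in space $N_1^{O(1)}$. Berger, Rompel, and Shor [BRS94] give a deterministic NC algorithm that approximates set cover within a factor $O(\log s)$. An NC algorithm can be evaluated in space $\mathrm{poly}(\log s)$, given read access to its input [Bor77]. So in space $N_1^{O(1)}$ we can enumerate a solution of size $N_1^{O(1)}|\mathcal X|=2^{N^{O(1)}}$.

This solution is a catalogue. If $w(A)\le D^{-8}$, then the set $\hat A$ of Lemma 4.2 is an element. A program covering it satisfies $\mu(A\setminus X)\le4^{-R}/2+1/N_1+6D^{-2}\le4^{-R}$. ∎

### 4.3 Simulation of the Pricing and Selection Steps

**Pricing Step:** Draw the samples for all $R$ iterations in advance. Create a node $(B,i)$ for every block and iteration. Its record contains

- the survey of $B$ and the sample of $B$ for iteration $i$, and
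- for every sampled $v\notin Z_0$ and every block $B'$ containing $v$, the number $\omega_{B'}\mu_{B'}(v)$ and the ball of $v$ in $H_{B'}$ with its features.

Add an arc from $(B,i)$ to $(B',i')$ for each such $B'$ and each $i'<i$.

The record of $(B,i)$ and the programs chosen at its out-neighbors determine the prices of the sampled vertices. By Lemma 4.4, they therefore determine the program chosen at $(B,i)$.

A vertex outside $Z_0$ lies in at most $n^{8\gamma}$ blocks, so the out-degree is $N^{O(1)}$. Every directed path has fewer than $R$ arcs. By (P3), a node reaches only $N_1^{O(1)}$ nodes. It collects their records by graph exponentiation and replays their choices in order. The replay is deterministic, so all machines agree.

**Selection Step:** Once the chosen programs are distributed, each vertex evaluates them on its balls. This gives all prices and all memberships in $Z$, in $Y_B$, and in the sets of $\mathcal W_B$. Each edge finds its new block by reading the lists of its two endpoints. Only the fractional matchings remain to be found.

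**Lemma 4.5.** *Given prices $y:V_B\to[0,2^R]$, edge values satisfying (2) can w.h.p. be computed in $O(1)$ rounds.*

*Proof.* Let $J=10\log D$ and $c_j=2^j/D$. Any sequence of estimates $f_0,\dots,f_J$ defines sets
$$A_0=V_B,\qquad A_{j+1}=\Big\{v\in A_j:\ \sum_{i\le j}c_if_i(v)<y(v)\Big\}.$$
Let $\bar x(e)$ be $w(e)$ times the sum of $c_j$ over all $j\le J$ with $e$ inside $A_j$. Let $\Gamma(v)=\bar x(v)/\mu(v)$. For $\bar x(uv)>0$, put
$$x(uv)=\bar x(uv)\cdot\min\{1,\ y(u)/\Gamma(u),\ y(v)/\Gamma(v)\},$$
and let $x$ be zero on the other edges. For every sequence, $x$ satisfies the first condition of (2).

The value $x(v)/\mu(v)$ lies in $[0,2^R]$, has mean $2|x|$, and is determined by the features and prices within two hops of $v$. There are $2^{N_1^{O(1)}}$ sequences. From a fresh survey that includes the prices, one machine therefore w.h.p. finds a sequence that maximizes $|x|$ up to an additive $2^{-R}$. It remains to exhibit one good sequence.

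Choose $f_j=d_{A_j}$ inductively. The error $\epsilon=\sum_jc_j|f_j-P1_{A_j}|$ has mean at most $2c_JD^{-11}\le1/D$. Put $\Gamma_j=\sum_{i\le j}c_iP1_{A_i}$. Then $\Gamma(v)=\Gamma_j(v)$ for the last $j\le J$ with $v\in A_j$.

We have $\Gamma_0\le1/D$. For $j\ge1$ and $v\in A_j$, we have $\Gamma_j(v)\le3\Gamma_{j-1}(v)\le3(y(v)+\epsilon(v))$. Hence
$$\Gamma\le3y+3\epsilon+1/D\ \text{ everywhere},\qquad\Gamma\ge y-\epsilon\ \text{ outside }A_{J+1}.$$

The first inequality gives $|\bar x|=O(2^R)$, so $w(A_{J+1})\le|\bar x|/c_J\le D^{-8}$. The catalogue thus has an entry with $\mu(A_{J+1}\setminus X)\le4^{-R}$. By the second inequality, its loss is at most $2|\bar x|+1/D+2^{-R}$.

Finally, a vertex with $\Gamma>6y$ has $\Gamma\le6\epsilon+2/D$. The edges at such vertices carry at most $8/D$ of $|\bar x|$. All other edges are scaled down by a factor of at most six. So $|x|\ge(|\bar x|-8/D)/6$, which gives the second condition of (2). ∎

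**Runtime:** The partition step takes $O(\Lambda^3)$ rounds and the features take $O(\Lambda^4)$ rounds. Collecting the balls and simulating the pricing step take $O(\Lambda)$ rounds. Everything else takes $O(1)$ rounds.

**Memory Footprint:** We store $N_1^{O(1)}=n^{o(1)}$ words for each edge, each block, and each pair of a block and one of its vertices. There are $n^{1+o(1)}$ such objects, and all local computations run in space $N_1^{O(1)}$.

Together with Lemmas 3.4 and 3.5, this proves Lemma 2.3 and hence Theorem 1.1.
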